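\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,amsmath}
\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{lem}[teo]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}{Definition}[section]
\theoremstyle{remark}
\newtheorem{oss}[teo]{Remark}
\newcommand{\re}{\mathbb{R}}
\newcommand{\dist}{\operatorname{dist}}
\numberwithin{equation}{section}
\begin{document}

\title[Stable two-layer solutions for the half-Laplacian]{Stable two-layer solutions of bistable equations for the half-Laplacian in dimensions eight and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 35R11, 35J61; Secondary: 35B35, 35B40, 35B08.}
\keywords{Half-Laplacian, stable solutions, interacting layers, multiplicity.}

\begin{abstract}
We prove that, for $n\geq3$ and $f$ bistable, the equation $(-\Delta)^{1/2}u=f(u)$ in $\re^n$ has bounded stable axially symmetric solutions which are not one-dimensional if and only if $n\geq 8$. The nodal set of the solutions that we construct consists of two graphs $|z|\sim r/\sqrt{(n-2)\log r}$, and its blow-down is a hyperplane counted twice.

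Thus the rigidity of stable solutions breaks down in $\re^8$ for a reason unrelated to the Simons cone. The phenomenon is nonlocal: for the classical Allen-Cahn equation no such solution exists up to dimension $10$.
\end{abstract}
\maketitle

\section{Introduction and results}

We study stable solutions of
\begin{equation}\label{eq}
(-\Delta)^{1/2}u=f(u)\quad\mbox{in }\re^n,
\end{equation}
where $f$ is bistable in the following sense:
\begin{equation}\label{hf}
f\in C^2(\re)\mbox{ is odd},\quad f>0\mbox{ in }(0,1),\quad f(1)=0,\quad f'(0)>0>f'(1).
\end{equation}
The model cases are the Allen-Cahn nonlinearity $u-u^3$ and the Peierls-Nabarro nonlinearity $\sin(\pi u)$.

The motivation comes from De Giorgi's conjecture, which predicts that bounded monotone solutions of $-\Delta u=u-u^3$ are one-dimensional when $n\leq 8$. After the work of Savin \cite{S} and the counterexample of del Pino, Kowalczyk and Wei \cite{dPKW} for $n\geq9$, it has recently been proved in \cite{OAI}, by showing that stable solutions in $\re^7$ are one-dimensional. For equation \eqref{eq}, stable solutions were classified in $\re^2$ by Cabr\'e and Sol\`a-Morales \cite{CSM}, in $\re^3$ by Figalli and Serra \cite{FS}, and in $\re^7$, for $f(u)=u-u^3$, in the preprint \cite{P}. Savin \cite{S2} proved that global minimizers with asymptotically flat level sets are one-dimensional in every dimension.

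This leaves the question of which stable solutions appear in $\re^8$. The natural candidates are modelled on singular minimal cones. For \eqref{eq}, Cinti \cite{Ci} constructed saddle-shaped solutions, which vanish on the Simons cone, and proved that they are unstable in $\re^4$ and $\re^6$. Felipe-Navarro and Sanz-Perela \cite{FNSP} proved their stability in even dimensions $n\geq14$. Their classical counterparts are global minimizers in even dimensions $n\geq8$, by a result of Lee and Sarnataro \cite{LS}.

For the Laplacian, stable solutions which are flat at infinity remain rigid beyond dimension $8$. Up to dimension $10$, axially symmetric stable solutions are one-dimensional (Gui, Wang and Wei \cite{GWW}), and stable layers which collapse onto a hyperplane satisfy uniform $C^{2,\alpha}$ estimates \cite{WW,LLW}. Up to dimension $9$, the blow-downs of nonconstant stable solutions have multiplicity one \cite{LZ}. In this work we show that, for the half-Laplacian, all three statements fail in $\re^8$.

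We write
$$x=(y,z)\in\re^N\times\re,\qquad N=n-1,\qquad r=|y|,$$
and $\Lambda=(-\Delta)^{1/2}$. The kernel of $\Lambda$ is $K(x)=c_n|x|^{-n-1}$, with $c_n=\Gamma(\frac{n+1}2)\pi^{-\frac{n+1}2}$.

\begin{defin}
A solution $u$ is \emph{axially symmetric} if it depends only on $r$ and $z$. It is \emph{stable} if, for every $\xi\in C_c^\infty(\re^n)$,
$$Q_u(\xi):=\frac12\iint(\xi(x)-\xi(x'))^2K(x-x')\,dx\,dx'-\int f'(u)\xi^2\,dx\geq0 .$$
\end{defin}

This is equivalent to the stability of the harmonic extension $v(x,\lambda)$ of $u$ in $\re^{n+1}_+$, which is the notion used in \cite{CSM,Ci}. We denote by $u_0$ the \emph{layer solution} of \cite{CSM}: the increasing solution of \eqref{eq} in $\re$ with $u_0(0)=0$ and $u_0(\pm\infty)=\pm1$.

The following is our main result.

\begin{teo}\label{main}
Let $n\geq8$ and let $f$ satisfy \eqref{hf}. Then there exist $H_0>0$ and a family $\{u^H\}_{H\geq H_0}$ of stable, axially symmetric solutions of \eqref{eq}, with $|u^H|<1$, such that:
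\begin{enumerate}
\item[(a)] $u^H$ is even in $z$, $\partial_zu^H>0$ for $z>0$, and $\partial_ru^H<0$ for $r>0$;
\item[(b)] $\{u^H=0\}=\{|z|=h(r)\}$, where $h(0)=H$ and, as $r\to\infty$,
$$h'(r)\to0,\qquad h(r)=(1+o(1))\frac{r}{\sqrt{(n-2)\log r}};$$
\item[(c)] $u^H(x)-u_0(|z|-h(r))\to0$ uniformly as $|x|\to\infty$;
\item[(d)] $u^H$ is strictly decreasing in $H$. For local uniform convergence, it is continuous in $H$ and tends to $-1$ as $H\to\infty$.
\end{enumerate}
\end{teo}

The dimension is optimal.

\begin{teo}\label{low}
Let $3\leq n\leq7$ and $f\in C^2(\re)$. Then every bounded, stable, axially symmetric solution of \eqref{eq} depends only on $z$.
\end{teo}

Theorem \ref{low} is a short adaptation of an argument of Cabr\'e and Ros-Oton \cite{CR}, and for $f(u)=u-u^3$ it is contained in \cite{P}. The new result is Theorem \ref{main}, which has the following consequences in every dimension $n\geq8$.
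\begin{itemize}
\item The nodal sets of $u^H(R\,\cdot)$ converge, as $R\to\infty$, to the hyperplane $\{z=0\}$ with multiplicity two. In particular, minimality cannot be weakened to stability in Savin's theorem \cite{S2}.
\item These nodal sets are the graphs of $\pm h(R|y|)/R$, whose $C^{1,\alpha}$ seminorms in $B_1$ grow at least like $R^\alpha$. Hence no uniform $C^{1,\alpha}$ estimate holds for flat stable layers.
\item Bounded stable solutions need not be global minimizers. Indeed, $u^H(0)<0$ while $u^H(R\,\cdot)\to1$ in $L^1_{\rm loc}$, and the density estimates of \cite{SV} forbid this for a minimizer.
\end{itemize}

The mechanism is the following. Two layers at heights $\pm h$ attract each other with a force $1/(\pi h)$, while each of them has a logarithmic surface tension. The two effects balance when
\begin{equation}\label{red}
\log h\;\Delta h=\frac1h\quad\mbox{in }\re^N.
\end{equation}
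If the logarithm is frozen, \eqref{red} has the conical solution $kr$, where from now on
$$k:=(N-1)^{-1/2}.$$
By Hardy's inequality this solution is stable exactly when $N-1\leq(N-2)^2/4$, which for $N\geq2$ means $N\geq7$.

The closest earlier results concern nonlocal minimal surfaces of order close to $1$. D\'avila, del Pino and Wei \cite{DdPW} found that two nearly parallel sheets of such a surface interact through an equation of the form $\Delta h=h^{-s}$. This was developed in \cite{CDSV,DSTV}, and \cite{DSTV} shows that stable cones in $\re^8$ can converge to a double hyperplane as the order tends to $1$. Stable solutions of $\Delta h=1/h$ were studied by Meadows \cite{Me}. Two-layer solutions of the classical Allen-Cahn equation, governed by the Liouville equation, were constructed by gluing in \cite{AdPW}.

We do not use gluing. Here the natural expansion parameter is a negative power of $\log r$, and errors of that size are far larger than the decaying solutions of the linearized problem. Instead, we hold the two layers apart with a small force acting far from the origin, and we move this force to infinity. The danger is that the gap at the origin collapses suddenly along the way. We rule this out by proving that the forced solution is strictly stable as long as the gap is large. The scheme is modelled on the continuation of the minimal branch in the Gelfand problem \cite{JL}. Its main ingredients are:
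\begin{itemize}
\item[i)] the derivation of \eqref{red} in the viscosity sense;
\item[ii)] a pointwise bound on the slope of the layers, obtained by applying the maximum principle between two columns selected with a maximal function;
\item[iii)] a representation of $Q_u$ based on $|u_z|$, which reduces stability to a Hardy inequality with a logarithmic weight.
\end{itemize}
We do not classify the stable solutions in $\re^8$, and we do not treat other powers of the Laplacian.

The plan of the paper is the following:
\begin{itemize}
\item Section 2 contains the construction of supersolutions and subsolutions.
\item Section 3 introduces the forced problem and its minimal solutions.
\item Section 4 determines the growth of their nodal sets.
\item Section 5 gives the slope estimate.
\item Section 6 establishes strict stability.
\item Section 7 completes the proofs of Theorems \ref{main} and \ref{low}.
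\end{itemize}

\section{Supersolutions and subsolutions}

Until the proof of Theorem \ref{low} we assume $N\geq7$ and \eqref{hf}. Unless stated otherwise, $C$ and $c$ are positive constants depending only on $n$ and $f$. We fix $c_0\in(0,1/2)$ and $\mu>1$ such that
$$f'(\tau)\leq-c_0\ \mbox{ if }\big||\tau|-1\big|\leq c_0,\qquad |f'|\leq\mu-1\ \mbox{ in }[-2,2].$$
The value of $c_n$ gives
\begin{equation}\label{const}
\int_{\re^N}K(y,z)\,dy=\frac1{\pi z^2},\qquad \frac{c_n|S^{N-1}|}{N}=\frac1\pi .
\end{equation}
We denote by $P_\lambda(x)=c_n\lambda(\lambda^2+|x|^2)^{-(n+1)/2}$ the Poisson kernel. For $\nu>0$, the kernel of $(\Lambda+\nu)^{-1}$ is $\mathcal G_\nu=\int_0^\infty e^{-\nu\lambda}P_\lambda\,d\lambda$.

By \cite{CSM}, the layer solution is unique and odd, and $c\leq(1+z^2)u_0'\leq C$. Schauder estimates for $u_0'$ then give $(1+z^2)|u_0''|\leq C$.

Let $\langle z\rangle$ be a smooth, even, convex function equal to $|z|$ for $|z|\geq1$. Let $\psi_0:\re\to[0,1]$ be smooth, with $\psi_0=0$ in $[-1,1]$ and $\psi_0=1$ outside $[-2,2]$. For $H$ large we set
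$$\ell_H:=H\sqrt{\log H}.$$
Given a smooth function $\varphi$ on $\re^N$, bounded together with its derivatives and with $\inf\varphi>0$, and given $M>0$, define
\begin{gather*}
g(y)=H\varphi(y/\ell_H),\qquad d=\frac{\langle z\rangle-g(y)}{\sqrt{1+|\nabla g(y)|^2}},\\
U_\pm=u_0(d)\pm\frac MH\,\psi_0\Big(\frac d{\log H}\Big).
\end{gather*}
The curvature term in the next lemma is computed as in the work of Imbert and Souganidis \cite{IS} on a single front.

\begin{lem}\label{barrier}
Let $M$ be large, depending on $\varphi$, and fixed. As $H\to\infty$,
\begin{align*}
\pm\big(\Lambda U_\pm-f(U_\pm)\big)&\geq\pm\frac1{\pi H}\Big(\Delta\varphi-\frac1\varphi\Big)(y/\ell_H)-\frac{o(1)}H&&\mbox{if }|d|\leq2\log H,\\
\pm\big(\Lambda U_\pm-f(U_\pm)\big)&\geq\frac{c_0M}{2H}&&\mbox{if }|d|\geq2\log H.
\end{align*}
The estimates are uniform in $x$, and depend on $\varphi$ only through $\inf\varphi$ and $\|\varphi\|_{C^3}$.
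\end{lem}

\begin{proof}
In this proof the constants may depend on $\varphi$. Let $U=u_0(d)$. We claim that $\Lambda U-f(U)=O(1/H)$ everywhere, and that
\begin{equation}\label{err}
\Lambda U-f(U)=\frac1{\pi H}\Big(\Delta\varphi-\frac1\varphi+o(1)\Big)\quad\mbox{if }|d|\leq2\log H .
\end{equation}
The lemma follows from the claim, because $|\Lambda\psi_0(d/\log H)|\leq C/\log H$, and $f'\leq-c_0$ between $U$ and $U_\pm$ wherever these functions differ.

Suppose that $|d(x)|\geq H\inf\varphi/4$. In $B_{cH}(x)$, $U$ differs from one of the constants $\pm1$ by $O(1/H)$, and $|D^2U|\leq C/H^2$. Hence $\Lambda U(x)$ and $f(U(x))$ are both $O(1/H)$.

Otherwise we may assume by symmetry that $z\geq cH$. Define $d^+$ as $d$, with $z$ in place of $\langle z\rangle$, and let $U^+=u_0(d^+)$. Set $\ell=\ell_H$ and $\kappa=H/\ell^2=1/(H\log H)$. For $|z|\leq3\ell$ we have
$$|\nabla d^+|=1+O(\kappa|d^+|),\qquad D^2d^+=-D^2g+o(\kappa)=O(\kappa).$$
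Write $d^+(x+w)=d^+(x)+p\cdot w+q(w)$, with $p=\nabla d^+(x)$ and $w=(w',w_n)$. Applied to $w\mapsto u_0(d^+(x)+p\cdot w)$ at $w=0$, the operator $\Lambda$ gives $|p|f(U^+(x))=f(U^+(x))+O(\kappa)$. Therefore
$$\Lambda U^+-f(U^+)=-\int_0^1\!\!\int_{|w|<\ell}u_0'\big(d^+(x)+p\cdot w+\theta q(w)\big)\,q(w)K(w)\,dw\,d\theta+O(1/\ell).$$
Here $|q|K\leq C\kappa|w|^{-N}$. The argument of $u_0'$ has derivative $1+o(1)$ in $w_n$, so the integral of $u_0'$ in $w_n$ is at most $2+o(1)$. Thus the unit ball and each shell $\{\rho<|w|<2\rho\}$ contribute $O(\kappa)$, for a total of $O(1/H)$.

Now let $|d(x)|\leq2\log H$ and $\log^2H\leq\rho\leq\ell/\log H$. On the corresponding shell, $q=-\frac12D^2g(y)(w',w')+o(\kappa\rho^2)$, and the measure $u_0'\,dw_n$ concentrates, with mass $2+o(1)$, on $|w_n|=o(\rho)$. By \eqref{const}, the shell contributes $(\Delta g(y)/\pi+o(\kappa))\log2$. The number of remaining shells is $o(\log H)$. Hence $\Lambda U^+-f(U^+)=(\Delta\varphi+o(1))/(\pi H)$.

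Finally, $U=U^+$ in $\{z'\geq1\}$, and so
$$\Lambda U(x)-\Lambda U^+(x)=-\int_{z'<1}(U-U^+)(x')K(x-x')\,dx'=O(1/H).$$
In $\{z'<1\}$, the function $U-U^+$ equals $2\cdot1_{\{z'<-g(y')\}}$ up to an error $C/(1+||z'|-g(y')|)$, which contributes $o(1/H)$. If $|d(x)|\leq2\log H$, then \eqref{const} and $|\nabla g|=o(1)$ show that the last integral equals $(1+o(1))/(\pi g(y))$. This proves \eqref{err}.
\end{proof}

We also record some bounds which follow from the decay of $u_0'$. If $\sigma>0$, $M\geq C/\sigma$ and $H$ is large, then
\begin{equation}\label{values}
\begin{aligned}
&U_+\geq-1+M/H\ \mbox{ in }\re^n,&&U_+\geq1+M/(2H)\ \mbox{ if }|z|\geq g+\sigma H,\\
&U_-\leq1-M/H\ \mbox{ in }\re^n,&&U_-\leq-1-M/(2H)\ \mbox{ if }|z|\leq g-\sigma H.
\end{aligned}
\end{equation}

\section{Minimal solutions of a forced problem}

We fix once and for all the following objects, where $\delta_0=1/500$.
\begin{itemize}
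\item A smooth radial function $\varphi_0:\re^N\to[\frac12,\frac45]$, constant near infinity, with $\varphi_0(\eta)=\frac12+\frac15|\eta|^2$ for $|\eta|\leq1.1$.
\item A number $A\geq\max\{8(N-1),\,5(2+\|\Delta\varphi_0\|_\infty)\}$, and $b=1+1/(4A)$.
\item A smooth nonincreasing function $\omega$ with $\omega(\tau)=1+A(1-\tau)$ for $\tau\leq1+1/(2A)$, and $\omega=0$ in $[2,\infty)$.
\item A smooth nonincreasing function $m$ with $m=2$ in $(-\infty,0]$, and $m=0$ in $[\delta_0,\infty)$.
\end{itemize}
For $T$ large and $a\geq1$ we consider the problem
\begin{equation}\label{forced}
\Lambda u=f(u)-F\ \mbox{ in }\re^n,\qquad F=F_{T,a}=\frac1{\pi T}\,\omega\Big(\frac{\langle z\rangle}T+m\Big(\frac r{\ell_T}-a\Big)\Big).
\end{equation}
The force satisfies $0\leq F\leq C/T$ and vanishes for $r\leq a\ell_T$. It is nonincreasing in $|z|$ and in $a$, and nondecreasing in $r$. Moreover,
\begin{equation}\label{dF}
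\|F_z\|_{C^1}\leq\frac C{T^2},\qquad |F_r|\leq\frac C{T\ell_T},\qquad |F_r|\leq\frac{C|F_z|}{\sqrt{\log T}}\ \mbox{ if }|z|\geq1 .
\end{equation}
Solutions of \eqref{forced} with $|u|\leq2$ are uniformly bounded in $C^{2,\alpha}$.

Let $\underline u$ be the function $U_-$ associated to $H=T$, $\varphi\equiv b$ and a fixed large $M$. Since $\omega(b)=3/4<1/b$, Lemma \ref{barrier} shows that $\underline u$ is a subsolution of \eqref{forced} for every $a$, if $T$ is large. It depends only on $|z|$, and it is nondecreasing in $|z|$ because $u_0'\geq c/\log^2T$ in the region where the cut-off varies.

\begin{prop}\label{minimal}
For $T$ large and $a\geq1$ there is a solution $u=u_{T,a}\geq\underline u$ of \eqref{forced} which lies below every supersolution $w$ with $\underline u\leq w\leq2$. It has the following properties:
\begin{enumerate}
\item[(i)] $u$ is axially symmetric and even in $z$, with $u_r\leq0$, and $u_z>0$ for $z>0$;
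\item[(ii)] $-1-C/T\leq u\leq1$, and $u>0$ for $|z|>bT$;
\item[(iii)] $u_{T,a}$ is nondecreasing and left-continuous in $a$;
\item[(iv)] $u_{T,1}(0,z)<0$ for $|z|\leq T/4$.
\end{enumerate}
\end{prop}

\begin{proof}
We iterate the order-preserving map $w\mapsto\mathcal G_\mu*(f(w)+\mu w-F)$, starting from $\underline u$. The iterates increase and stay below every supersolution as in the statement, in particular below $1$. Their limit is $u_{T,a}$, and (ii) follows.

The kernel $\mathcal G_\mu$ is radially decreasing, so each step preserves the symmetries and the monotonicity in $r$ and $|z|$. In addition, $\mathcal G_\mu$ maps odd functions of $z$ which are nonnegative and nontrivial in $\{z>0\}$ to functions which are positive there. Since $u_z=\mathcal G_\mu*((\mu+f'(u))u_z-F_z)$, we obtain (i).

Monotonicity in $a$ follows from minimality. The limit of $u_{T,a'}$ as $a'\uparrow a$ is a solution lying between $\underline u$ and $u_{T,a}$, and so it equals $u_{T,a}$.

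For (iv), consider the function $U_+$ associated to $H=T$, $\varphi=\varphi_0$ and a large $M$. If $r\leq1.1\,\ell_T$, then $\Delta\varphi_0=2N/5>2\geq1/\varphi_0$. If $r\geq1.1\,\ell_T$ and $|d|\leq2\log T$, then $\pi TF_{T,1}\geq A/5$. By Lemma \ref{barrier}, $U_+$ is a supersolution for $a=1$. By \eqref{values} it lies above $\underline u$. Hence $u_{T,1}\leq U_+$.
\end{proof}

From now on, $u$ denotes a solution $u_{T,a}$ with $T$ large and $u(0)<0$. Its nodal set is then
$$\Gamma=\{|z|=h(r)\},\qquad h\mbox{ nondecreasing},\qquad 0<h\leq bT .$$
We write $\ell(r)=\ell_{h(r)}$ and $\mathcal L=\Lambda-f'(u)$. We will use the ground state representation (see \cite{FLS})
\begin{equation}\label{ground}
Q_u(\Psi\zeta)=\frac12\iint\Psi(x)\Psi(x')(\zeta(x)-\zeta(x'))^2K(x-x')+\int\zeta^2\,\Psi\,\mathcal L\Psi ,
\end{equation}
valid for bounded $\Psi\in C^{1,\alpha}$ and compactly supported Lipschitz $\zeta$.

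\begin{lem}\label{tail}
For every $x\in\re^n$,
\begin{equation}\label{tails}
\big|1-|u(x)|\big|\leq\frac C{1+\dist(x,\Gamma)}+\frac CT .
\end{equation}
\end{lem}

\begin{proof}
We first show that $|u(x)|\geq1-c_0$ if $T$ and $\dist(x,\Gamma)$ are large. If not, a sequence of translates converges to a solution $w\not\equiv\pm1$ of \eqref{eq} which has one sign, say $0\leq w\leq1$.

We have $\mathcal Lu_z=-F_z\geq0$ in $\{z>0\}$. Taking $\Psi=u_z$ and $\zeta$ even in \eqref{ground}, we see that $Q_u\geq0$ on odd functions supported away from $\{z=0\}$. Since $f'(0)>0$, this prevents $u$ from being close to $0$ in very large balls. Hence $w\not\equiv0$, and so $w>0$. Small multiples of the first Dirichlet eigenfunction of $\Lambda$ in a large ball are strict subsolutions. Sliding them gives $\inf w>0$. Then $f(\inf w)\leq0$, that is, $w\equiv1$. This is a contradiction.

Now let $\rho=\dist(x,\Gamma)$ be large. In $B_{\rho/2}(x)$, the function $w=1\mp u$ solves $\Lambda w+c(\cdot)w=\pm F$ with $c(\cdot)\geq c_0$. We compare $\pm w$ with $3\psi_0(4|\cdot-x|/\rho)+C/\rho+C/T$ and obtain \eqref{tails}.
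\end{proof}

\section{Growth of the nodal set}

Consider a sequence of solutions $u_j$ as above, points $y_j\in\re^N$, and numbers $H_j\to\infty$ with $H_j\leq2T_j$. Set
$$\tilde h_j(\eta)=h_j(|y_j+\ell_{H_j}\eta|)/H_j ,$$
and let $h_*$ and $h^*$ be the lower and upper half-relaxed limits of $\tilde h_j$, with values in $[0,\infty]$.

\begin{lem}\label{visc}
Let $\varphi$ be smooth, with $\varphi(\eta_0)>0$.
\begin{enumerate}
\item[(i)] If $\varphi$ touches $h_*$ from below at $\eta_0$, then $\Delta\varphi\leq1/\varphi$ at $\eta_0$.
\item[(ii)] If $\varphi$ touches $h^*$ from above at $\eta_0$, and the forces vanish over a fixed neighbourhood of $\eta_0$, then $\Delta\varphi\geq1/\varphi$ at $\eta_0$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that (i) fails. We may assume that the contact is strict and that $\varphi$ is as in Section 2. Then there are small $\delta,\sigma>0$ with the following properties, where the balls are centered at $\eta_0$. First, $\Delta\varphi>1/(\varphi+\theta)+\delta$ in $B_{3\delta}$ for $|\theta|\leq2\sigma$. Second, for $j$ large,
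$$\tilde h_j\geq\varphi-\sigma\ \mbox{ in }B_{3\delta},\qquad\tilde h_j\geq\varphi+3\sigma\ \mbox{ in }B_{3\delta}\setminus B_{\delta/2}.$$
Let $U_+^\theta$ be the barrier associated to $H=H_j$, $\varphi+\theta$ and $M\gg1/\sigma$, translated by $y_j$.

By \eqref{values} and \eqref{tails}, $U_+^\theta>u_j$ on every vertical line near which $\tilde h_j\geq\varphi+\theta+\sigma$. Thus the inequality holds over $\overline B_{2\delta}$ for $\theta=-2\sigma$, and over $\overline B_{2\delta}\setminus B_\delta$ for all $|\theta|\leq2\sigma$. It also holds uniformly for $|z|$ large. For $\theta=2\sigma$ it fails along a subsequence, because $\tilde h_j<\varphi+2\sigma$ at some point of $B_\delta$.

Hence, for some $\theta$, we have $U^\theta_+\geq u_j$ over $B_{2\delta}$, with equality at a point $x$ over $B_\delta$. At this point
$$\Lambda U_+^\theta\leq\Lambda u_j+\frac C{\delta\ell_H}\leq f(U_+^\theta)+\frac{o(1)}H ,$$
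since $F\geq0$. This contradicts Lemma \ref{barrier}.

The proof of (ii) is the same, using $U_-$, the bound $u_j\geq-1-C/H$, and the fact that $F=0$ at the contact point.
\end{proof}

\begin{cor}\label{compact}
Let $\Omega\subset\re^N$ be a domain. Suppose that $\tilde h_j\geq c>0$ in $\Omega$ and that $\tilde h_j(\eta_j)$ is bounded for some $\eta_j\to\eta\in\Omega$. Then a subsequence of $\tilde h_j$ converges locally uniformly in $\Omega$ to a continuous function $\tilde h$. Where the forces vanish, $\tilde h$ is a classical solution of $\Delta\tilde h=1/\tilde h$.
\end{cor}

\begin{proof}
By Helly's theorem we may assume that the monotone radial profiles converge pointwise. Then $h_*$ is a nondecreasing function of the distance to a point or, if $|y_j|/\ell_{H_j}\to\infty$, of a linear coordinate. By Lemma \ref{visc}(i), $h_*$ minus a quadratic function is superharmonic in $\Omega$, and it is not identically $+\infty$.

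A superharmonic function of one variable, or a radial one away from its center, is finite and continuous. At the center, continuity follows from the mean value inequality and monotonicity. Hence $h_*$ is continuous, and monotonicity gives $h^*=h_*$. The last statement follows from Lemma \ref{visc}.
\end{proof}

\begin{lem}\label{ode}
Let $\tilde h(\rho)$ be a bounded, nondecreasing, radial solution of $\Delta\tilde h=1/\tilde h$ in $\{0<\rho<\rho_1\}\subset\re^N$, with $\tilde h\geq(1-\delta_0)k\rho$. Then
$$k\rho\leq\tilde h(\rho)\leq k\rho+\tilde h(0+).$$
\end{lem}

\begin{proof}
In the variable $\tau=\log\rho$, the function $w=\tilde h/\rho-k$ solves
$$\ddot w+N\dot w+Vw=0,\qquad V=(N-1)(1+k\rho/\tilde h).$$
Since $N\geq7$, we have $N-1\leq V\leq2.01(N-1)<N^2/4$. The function $W=e^{N\tau/2}w$ solves $\ddot W=(N^2/4-V)W$ and tends to $0$ at $-\infty$. By the maximum principle, either $w\equiv0$ or $w$ has no zeros.

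Suppose that $w<0$. Then $w$ is bounded, and so
$$\dot w(\tau)=e^{-N\tau}\int_{-\infty}^\tau e^{N\tau'}V|w|\,d\tau'>0 .$$
Thus $|w|$ is decreasing, and the same formula shows that $\dot w$ is bounded below by a positive constant near $-\infty$. This contradicts the boundedness of $w$. Hence $\tilde h\geq k\rho$.

It follows that $(\rho^{N-1}\tilde h')'\leq\rho^{N-2}/k$. Since $\liminf_{\rho\to0}\rho\tilde h'=0$, we get $\tilde h'\leq1/(k(N-1))=k$.
\end{proof}

\begin{prop}\label{growth}
There is $H_1$ such that, if $h(0)\geq H_1$, then
\begin{equation}\label{two}
(1-\delta_0)kr\leq\ell(r)\leq(1+\delta_0)(kr+\ell(0))\quad\mbox{for }0\leq r\leq a\ell_T .
\end{equation}
\end{prop}

\begin{proof}
Otherwise there are solutions with $h_j(0)\to\infty$, and a first radius $r_j\leq a_j\ell_{T_j}$ at which one of the two inequalities becomes an equality. Take $y_j=0$ and $H_j=h_j(r_j)$. Along a subsequence, $r_j/\ell_{H_j}\to\rho_1<\infty$ and $\ell_j(0)/\ell_{H_j}\to\gamma\geq0$, with
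\begin{equation}\label{alt}
(1-\delta_0)k\rho_1=1\qquad\mbox{or}\qquad(1+\delta_0)(k\rho_1+\gamma)=1 .
\end{equation}
For $r\leq r_j$ we have $h_j(r)/H_j\geq\ell_j(r)/\ell_{H_j}$. Wherever the right-hand side stays bounded away from zero, the ratio of the two sides tends to $1$.

Therefore $h_*\geq\max\{\gamma,(1-\delta_0)k\min(\rho,\rho_1)\}$. Corollary \ref{compact} gives a limit $\tilde h$ which is continuous in $\re^N\setminus\{0\}$, and in all of $\re^N$ if $\gamma>0$. It satisfies $\tilde h(\rho_1)=1$ and solves $\Delta\tilde h=1/\tilde h$ for $0<\rho<\rho_1$.

Moreover, $\tilde h(0+)=\gamma$. This holds by continuity if $\gamma>0$, and by the upper bound in \eqref{two} if $\gamma=0$. Lemma \ref{ode} now gives $k\rho_1\leq1\leq k\rho_1+\gamma$, which is also true if $\rho_1=0$. This contradicts \eqref{alt}.
\end{proof}

From now on we assume that $h(0)\geq H_1$. Since $h\leq bT$, estimate \eqref{two} implies
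\begin{equation}\label{global}
a\leq C,\qquad c\,\ell(r)\leq\ell(0)+\min\{r,\ell_T\}\leq C\ell(r)\quad\mbox{for all }r\geq0 .
\end{equation}
Since $h(r')/h(r)\geq\ell(r')/\ell(r)$ for $r'\leq r$, we deduce that
\begin{equation}\label{doubling}
h(r')\geq c\,h(r)\min\{1,r'/r\},
\end{equation}
and also that $h(r')\geq c\,h(r)$ if $|r'-r|\leq c\,\ell(r)$. Corollary \ref{compact} can therefore be applied around arbitrary points $y_j$, with $H_j=h_j(|y_j|)$. Because $h(r)/\ell(r)\to0$, we obtain for each fixed $L$
\begin{equation}\label{slow}
\sup_{|r'-r|\leq Lh(r)}|h(r')-h(r)|=o(h(r))\quad\mbox{as }h(r)\to\infty,
\end{equation}
uniformly in $T$, $a$ and $r$.

\section{The slope of the nodal set}

Estimate \eqref{slow} says that the layers are flat at the scale of the gap. In this section we transfer this information to all smaller scales.

Let $v$ be the harmonic extension of $u$, and let $\mathcal T=\{|u|\leq1-c_0\}$. By \eqref{tails}, $\mathcal T$ lies within distance $C$ of $\Gamma$. The monotonicity of $u$ in $r$ and in $|z|$ gives
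\begin{equation}\label{BV}
\int_{B_\rho(x)}|\nabla u|\leq C\rho^N\quad\mbox{for every ball}.
\end{equation}
Here we use that a sphere $\{|y|=r\}$ meets a ball of radius $\rho$ of $\re^N$ in a set of area at most $C\rho^{N-1}$.

\begin{lem}\label{repr}
For every unit vector $e\in\re^n$ and every $\lambda\geq0$,
$$|\partial_ev(x,\lambda)|\leq C\int_{\mathcal T}\frac{(1+\lambda)\,|\partial_eu(x')|}{(1+\lambda+|x-x'|)^{n+1}}\,dx'+C\|\partial_eF\|_\infty .$$
\end{lem}

\begin{proof}
Let $w=1_{\mathcal T}|\partial_eu|$. Kato's inequality gives $(\Lambda+c_0)|\partial_eu|\leq Cw+|\partial_eF|$. Hence $w\leq|\partial_eu|\leq C\mathcal G_{c_0}*w+C\|\partial_eF\|_\infty$. We iterate this inequality $n+1$ times. The $(n+1)$-fold convolution of $\mathcal G_{c_0}$ equals $\frac1{n!}\int_0^\infty\tau^ne^{-c_0\tau}P_\tau\,d\tau\leq CP_1$. It remains to convolve with $P_\lambda$.
\end{proof}

\begin{prop}\label{slope}
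For every $\varepsilon>0$ there is $H_\varepsilon$ such that, if $h(r_0)\geq H_\varepsilon$, then
$$0\leq-u_r(r_0,z)\leq\varepsilon\,u_z(r_0,z)\quad\mbox{for }|z-h(r_0)|\leq h(r_0)/2 .$$
In particular, $0\leq h'(r_0)\leq\varepsilon$.
\end{prop}

\begin{proof}
It is enough to prove the estimate with $C\varepsilon$ in place of $\varepsilon$, for $\varepsilon$ small.

\emph{Step 1: choice of a box.} Let $H=h(r_0)$ and $I=\{r\geq0:|r-r_0|\leq2H/\varepsilon\}$, and set
$$J(r)=h'(r)+\int_{|z|<2H}|u_r(r,z)|\,dz .$$
Since $h$ and $u$ are monotone in $r$, \eqref{slow} and \eqref{tails} give $\int_IJ=o(H)$. By the weak $L^1$ bound for the maximal function, if $H$ is large there are $r_1\in(r_0-2H,r_0-H)$ and $r_2\in(r_0+H,r_0+2H)$ such that
\begin{equation}\label{good}
\int_{I\cap\{|r-r_i|<\rho\}}J\leq\varepsilon\rho\quad\mbox{for all }\rho>0 .
\end{equation}
Define
$$D=\{r_1<r<r_2,\ |z-H|<H/2,\ 0<\lambda<H\}.$$
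If $r_0\leq2H$, we do not choose $r_1$ and we drop the condition $r>r_1$.

\emph{Step 2: estimates on the boundary.} Let $(x,\lambda)$ belong to one of the closed faces of $D$ other than the bottom one, and let $\varrho=1+\lambda+|z-h(r)|\leq3H$. We claim that
\begin{equation}\label{faces}
-v_r(x,\lambda)\leq C\varepsilon\,\frac{1+\lambda}{\varrho^2},\qquad v_z(x,\lambda)\geq c\,\frac{1+\lambda}{\varrho^2}.
\end{equation}
Observe that
$$1+\lambda+\dist(x,\mathcal T)\geq c\varrho,\qquad\int_{\mathcal T\cap B_\rho(x)}|u_r|\leq C\varepsilon\rho^N\ \mbox{ for }c\varrho\leq\rho\leq H/\varepsilon .$$
On the faces $r=r_i$ this follows from \eqref{good}, which in particular gives $|h(r')-h(r_i)|\leq\varepsilon|r'-r_i|$ in $I$. On the other faces it follows from $\varrho\geq H/3$ and $\int_IJ=o(H)$.

We insert these bounds in Lemma \ref{repr} and sum over dyadic shells, using \eqref{BV} for $\rho\geq H/\varepsilon$. Since $\|F_r\|_\infty=o(H^{-2})$ by \eqref{dF}, we obtain the first inequality in \eqref{faces}.

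For the second one, recall that $(\Lambda+\mu)u_z\geq u_z$ in $\{z>0\}$, and that $u_z$ is odd in $z$. Hence
$$v_z(x,\lambda)\geq\int_1^2e^{-\mu\tau}v_z(x,\lambda+\tau)\,d\tau .$$
Writing $\bar x'=(y',-z')$, we have
$$v_z(x,\lambda+\tau)=\int_{z'>0}\big(P_{\lambda+\tau}(x-x')-P_{\lambda+\tau}(x-\bar x')\big)u_z(x')\,dx' .$$
Let $\rho=\min\{C_1\varrho,H/2\}$ with $C_1$ large, and consider the cylinder $\{|y'-y|<\rho,\ |z'-h(r)|<\rho\}$. Its two bases are at distance at least $c\rho$ from $\Gamma$. By \eqref{tails}, the integral of $u_z$ over the cylinder is at least $c\rho^N$. In the cylinder $z,z'\geq H/3$, so the kernel above is at least $c(1+\lambda)\varrho^{-n-1}$. This proves \eqref{faces}.

\emph{Step 3: maximum principle.} Let $\Theta$ be the maximum of $-v_r/v_z$ in $\overline D$. Suppose that $\Theta$ exceeds both $\varepsilon$ and the bound $C\varepsilon$ given by \eqref{faces}. The function $Z=-v_r-\Theta v_z\leq0$ is negative on the axis and on the faces considered in Step 2. Away from the axis it satisfies $\Delta Z=-(N-1)v_r/r^2\geq0$. Therefore it vanishes at an interior point of the bottom face, and there $-\partial_\lambda Z>0$ by Hopf's lemma. However, at that point
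$$-\partial_\lambda Z=f'(u)Z+F_r+\Theta F_z\leq0,$$
by the last inequality in \eqref{dF}. This is a contradiction.
\end{proof}

\section{Strict stability}

\begin{prop}\label{strict}
There is $H_0\geq H_1$ such that, if $h(0)\geq H_0$, then
$$Q_u(\xi)\geq\frac c{T^2}\int\xi^2\quad\mbox{for all }\xi\in C_c^\infty(\re^n).$$
\end{prop}

\begin{proof}
We choose, in this order, a small $\varepsilon$, a large $L\geq1/\varepsilon$, and a large $H_0$. By Proposition \ref{slope} we may assume that $|h'|\leq\varepsilon^2$ everywhere. We write $h=h(|y|)$ and $H=h(0)$, and we set
$$\mathcal N^\pm=\{|z\mp h|\leq3L\},\qquad\mathcal N=\mathcal N^+\cup\mathcal N^- .$$

\emph{Step 1: the interaction of the two layers.} Let $\chi(z)$ be the derivative of $\langle z\rangle$. Then $\chi u_z\geq0$ and
$$\mathcal L(\chi u_z)(x)=|\chi F_z|+E(x),\qquad E(x)=\int(\chi(z)-\chi(z'))\,u_z(x')K(x-x')\,dx' .$$
We claim that
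\begin{equation}\label{inter}
E\geq-\frac{C_2}{h^2}\ \mbox{ in }\re^n,\qquad E\geq-\frac{1+C\varepsilon}{\pi h^2}\ \mbox{ in }\mathcal N,
\end{equation}
where $C_2$ depends only on $n$ and $f$.

By \eqref{BV}, the region $|x-x'|\geq h/4$ contributes $O(h^{-2})$ to $E$. If $|z|\geq h/2$, there is no other contribution. If $|z|\leq h/2$, Lemma \ref{repr}, \eqref{BV} and \eqref{dF} give $|u_z|\leq C/h^2$ in $B_{h/4}(x)$. Local Schauder estimates for $\mathcal Lu_z=-F_z$ then give $|\nabla u_z|\leq C/h^2$ in $B_1(x)$. Hence the ball $B_{h/4}(x)$ also contributes $O(h^{-2})$.

Now let $x\in\mathcal N^+$, the other case being symmetric. Then
$$E(x)\geq-2\int_{z'<0}|u_z(x')|K(x-x')\,dx' .$$
On each vertical half-line $\{z'<0\}$, the measure $|u_z|\,dz'$ has mass at most $2+C\varepsilon$. By \eqref{tails}, at most $C\varepsilon$ of this mass lies outside $\mathcal N^-$. If $x'\in\mathcal N^-$ and $|y-y'|\leq h/\varepsilon$, then $z-z'=2h(1+O(\varepsilon))$. The region $|y-y'|\geq h/\varepsilon$ contributes at most $C\varepsilon^2/h^2$. By \eqref{const}, the integral is at most $(2+C\varepsilon)/(4\pi h^2)$. This proves \eqref{inter}.

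\emph{Step 2: a positive reference function.} Let $\psi$ be the mollification, at scale $L/4$, of the characteristic function of $\{||z|-h|\geq2L\}$. Then $\psi=1$ outside $\mathcal N$, $|\Lambda\psi|\leq C/L$, and $f'(u)\leq-c_0$ on the support of $\psi$.

Let $p(y)$ be the mollification of $h^{-2}$ at unit scale. It is comparable to $h^{-2}$, and $|\nabla p|+|D^2p|\leq Ch^{-3}$. By \eqref{doubling} and $N>2$,
$$\int_{\re^N}\frac{p(y')\,dy'}{(h+|y-y'|)^{N+1}}\leq\frac C{h^3}.$$
Consequently $|\Lambda(p\psi)-p\Lambda\psi|\leq Ch^{-3}\log h$, and so $\mathcal L(p\psi)\geq c_0p\psi-C/(Lh^2)$.

Fix $M$ such that $c_0Mp\geq(C_2+2)h^{-2}$, and define
$$\Psi=\chi u_z+Mp\psi>0 .$$
If $L$ is large, \eqref{inter} gives
\begin{equation}\label{LPsi}
\mathcal L\Psi\geq\frac1{h^2}\ \mbox{ outside }\mathcal N,\qquad\mathcal L\Psi\geq|F_z|-\frac{1+C\varepsilon}{\pi h^2}\ \mbox{ in }\mathcal N .
\end{equation}
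Moreover, $\Psi\leq C$. By \eqref{tails}, the integral of $\Psi$ over each vertical section of $\mathcal N^\pm$ equals $2+O(\varepsilon)$.

\emph{Step 3: a logarithmic Hardy inequality.} Set
$$\beta=\frac{N-2}2,\qquad R(y)=\sqrt{H^2+|y|^2},\qquad\mathcal J(w)=\frac{c_n}{|w|^{N+2}}1_{\{|w|\geq6L/\varepsilon\}} .$$
The function $\Phi=R^{-\beta}$ satisfies $-\Delta\Phi\geq\beta^2\Phi/R^2$ in $\re^N$. We use Taylor's formula for $|w|\leq R/2$, and $\beta<N$ for $|w|\geq R/2$. With \eqref{const} we find
$$\int_{\re^N}(\Phi(y)-\Phi(y+w))\mathcal J(w)\,dw=-\frac{\Delta\Phi}{2\pi}\log\frac{\varepsilon R}{12L}+O\Big(\frac\Phi{R^2}\Big).$$
If $H_0$ is large, the ground state representation for the kernel $\mathcal J$ therefore gives
\begin{equation}\label{hardy}
\frac12\iint(\phi(y)-\phi(y'))^2\mathcal J(y-y')\geq\frac{\beta^2-\varepsilon}{2\pi}\int\frac{\log R}{R^2}\,\phi^2
\end{equation}
for every bounded, compactly supported $\phi$ on $\re^N$.

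\emph{Step 4: conclusion.} Write $\xi=\Psi\zeta$ and use \eqref{ground}. In the double integral we keep only the sets $\mathcal N^+\times\mathcal N^+$ and $\mathcal N^-\times\mathcal N^-$, which are treated in the same way.

Let $\phi(y)^2$ be the average of $\zeta^2$ over the section of $\mathcal N^+$ above $y$, with respect to $\Psi\,dz$. For $x,x'\in\mathcal N^+$ we have $K(x-x')\geq(1-C\varepsilon)\mathcal J(y-y')$. By the triangle inequality in $L^2$, the average of $(\zeta(x)-\zeta(x'))^2$ over two sections is at least $(\phi(y)-\phi(y'))^2$. By \eqref{hardy}, the part of the double integral coming from $\mathcal N^+$ is thus at least
\begin{equation}\label{gain}
\frac2\pi(\beta^2-C\varepsilon)\int\frac{\log R}{R^2}\,\phi^2\,dy .
\end{equation}

Suppose first that $r\leq(a+\delta_0)\ell_T$. By \eqref{two} and $a\geq1$, we have $\ell(r)\geq0.996\,kr$. Also $\ell(r)\geq H\sqrt{\log H}$. Hence $\ell(r)\geq0.99\,kR$. Since $N\geq7$, we have $N-1\leq0.96\,\beta^2$, and therefore
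\begin{equation}\label{dim}
\frac1{h^2}\leq\frac{\log\ell(r)}{\ell(r)^2}\leq\frac{N-1}{0.99^2}\,\frac{\log R}{R^2}\leq0.98\,\beta^2\,\frac{\log R}{R^2}.
\end{equation}
By \eqref{LPsi}, the integral of $\zeta^2\Psi\mathcal L\Psi$ over the section is at least $-\frac2\pi(1+C\varepsilon)\phi^2/h^2$. For $\varepsilon$ small, \eqref{dim} shows that the integrand of \eqref{gain} absorbs this term and leaves $c\phi^2/h^2$.

Suppose now that $r\geq(a+\delta_0)\ell_T$. Then $kT/2\leq h\leq bT$, so in $\mathcal N$ we have $|F_z|=A/(\pi T^2)\geq2/(\pi h^2)$. Hence $\mathcal L\Psi\geq c/h^2$ there.

Adding the contribution of $\re^n\setminus\mathcal N$, we get $Q_u(\xi)\geq c\int\Psi\zeta^2/h^2$. Since $\Psi\leq C$ and $h\leq bT$, the proposition follows.
\end{proof}

\section{Existence for $n\geq8$ and nonexistence for $n\leq7$}

Strict stability allows us to prescribe the gap at the origin.

\begin{lem}\label{shoot}
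Let $H\geq H_0$, let $T\geq4H$ be large, and define
$$a(T,H)=\sup\{a\geq1:\ u_{T,a}(0,H)\leq0\}.$$
Then $a(T,H)$ is finite, and the solution $u_{T,a(T,H)}$ satisfies $h(0)=H$.
\end{lem}

\begin{proof}
The set is nonempty by Proposition \ref{minimal}(iv), and bounded by \eqref{global}. Let $a=a(T,H)$ and $u=u_{T,a}$. By left-continuity, $u(0,H)\leq0$. Thus Proposition \ref{strict} applies, and $\mathcal L\geq2\delta$ on $L^2(\re^n)$ for some $\delta>0$.

For $a<a'<a+1$, the differences $F_{T,a}-F_{T,a'}$ are supported in a fixed compact set. They tend to zero uniformly as $a'\downarrow a$. Let $g\geq0$ be a smooth, compactly supported function equal to $1$ on that set, and let $\phi\in H^{1/2}(\re^n)$ solve $(\mathcal L-\delta)\phi=g$. Testing with the negative part of $\phi$ gives $\phi\geq0$. A bootstrap with the kernel $\mathcal G_\mu$ shows that $\phi$ is bounded and continuous.

For $\sigma>0$ small,
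$$\Lambda(u+\sigma\phi)-f(u+\sigma\phi)+F_{T,a'}\geq\sigma g-(F_{T,a}-F_{T,a'})+\sigma\delta\phi-C\sigma^2\phi^2 .$$
The right-hand side is nonnegative if $a'$ is close enough to $a$, depending on $\sigma$. By minimality, $u_{T,a'}\leq u+\sigma\phi$. If $u(0,H)<0$, this gives $u_{T,a'}(0,H)<0$ for some $a'>a$, against the definition of $a$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $H_0$ is an integer. The function $a(T,H)$ is nonincreasing in $H$, and therefore so is $u_{T,a(T,H)}$. Choose $T_j\to\infty$ such that these solutions converge in $C^2_{\rm loc}$ for every rational $H\geq H_0$. Since $F\leq C/T$, the limits $u^H$ solve \eqref{eq}. They satisfy $|u^H|\leq1$ and $u^H(0,H)=0$, and they are stable by Proposition \ref{strict}.

For a general $H$, the monotone limits of $u^{H'}$, as rational numbers $H'$ tend to $H$ from either side, are ordered solutions which vanish at $(0,H)$. By the strong comparison principle they coincide. Hence the sequence converges for every $H\geq H_0$. The same argument shows that $u^H$ is continuous in $H$.

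By Proposition \ref{slope}, the nodal graphs converge locally uniformly to the graph of a function $h$ with $h(0)=H$. Estimate \eqref{two}, now valid for all $r$, estimate \eqref{tails} with $T=\infty$, and Proposition \ref{slope} all pass to the limit. In particular $h(r)\to\infty$, and neither $\partial_zu^H$ nor $\partial_ru^H$ vanishes identically. The strong maximum principle gives $|u^H|<1$, property (a), and the strict ordering in (d). It follows that the nodal set is exactly $\{|z|=h(r)\}$. By \eqref{tails}, $u^H\to-1$ locally uniformly as $H\to\infty$.

Proposition \ref{slope} gives $h'(r)\to0$. To find the growth of $h$, let $r_j\to\infty$, $y_j=0$ and $H_j=h(r_j)$. By \eqref{two} we may assume that $r_j/\ell(r_j)\to\rho_1\in(0,\infty)$. Lemma \ref{visc} and Corollary \ref{compact} apply to $u^H$, with $F=0$, since their proofs use only the monotonicity of the solution, its bounds, and \eqref{tails}. As in the proof of Proposition \ref{growth}, now with $\gamma=0$, Lemma \ref{ode} gives $k\rho_1=1$. Thus $h\sqrt{\log h}/r\to k=(n-2)^{-1/2}$, which proves (b).

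Finally, consider translates of $u^H$ centered at points of the upper graph which tend to infinity. By Proposition \ref{slope}, every limit depends only on $z$. It is nondecreasing, vanishes at $0$, and tends to $\pm1$ by \eqref{tails}. Hence it is $u_0$. Together with \eqref{tails} and the symmetry in $z$, this proves (c).
\end{proof}

\begin{proof}[Proof of Theorem \ref{low}]
Figalli and Serra \cite{FS} proved that every bounded stable solution of \eqref{eq}, in any dimension, satisfies
$$\int_{B_R(x)}|\nabla u|\leq CR^{n-1}\log R\quad\mbox{for all }x\in\re^n,\ R\geq2 .$$
By convolution, the same bound holds for $\nabla_xv(\cdot,\lambda)$, where $v$ is the harmonic extension of $u$. Since $|\nabla v|\leq C/(1+\lambda)$, the integral of $v_r^2$ over the half-ball $B_R^+\subset\re^{n+1}_+$ is at most $CR^N\log^2R$.

We have $\Delta v_r=(N-1)v_r/r^2$ in $\re^{n+1}_+$, and $-\partial_\lambda v_r=f'(u)v_r$ on its boundary. Testing the stability of $v$ with $v_r\eta$ gives
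$$(N-1)\int_{\re^{n+1}_+}\frac{v_r^2\eta^2}{r^2}\leq\int_{\re^{n+1}_+}v_r^2|\nabla\eta|^2 .$$
Since $2\leq N\leq6$, we can choose $\gamma$ with $(N-2)/2<\gamma<\sqrt{N-1}$. Let $\eta$ be the product of $\min\{1,|(x,\lambda)|^{-\gamma}\}$ and a standard cut-off between $B_R^+$ and $B_{2R}^+$. In $B_R^+$ we have $|\nabla\eta|\leq\gamma\eta/r$. Therefore
$$(N-1-\gamma^2)\int_{B_R^+}\frac{v_r^2\eta^2}{r^2}\leq CR^{N-2-2\gamma}\log^2R\longrightarrow0 ,$$
and so $v_r\equiv0$.
\end{proof}

\end{document}
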